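\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\nom}{\overline{ht}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ori}{or}

\title{Drift and Wandering Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smooth interval maps with non-flat critical points have no wandering
intervals, provided that the order of each critical point is the same on
both sides. For unimodal maps this symmetry is known to be unnecessary. We
show that it cannot be dropped once there are two critical points. For every
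$r$ there is a $C^r$ bimodal map with negative Schwarzian derivative,
polynomial on each of its three laps, which has a wandering interval. In the
presence of a third critical point of high order, an arbitrarily weak
asymmetry is enough. Similar examples exist among critical circle coverings
of every degree. In each case the interval is carried by a tower with
positive drift.
\end{abstract}

\section{Introduction.}
A non-degenerate interval is called {\em wandering} for a map of the interval
or the circle if its forward images are pairwise disjoint and none of its
points is asymptotic to a periodic orbit. The topological classification of
one-dimensional maps rests on the absence of such intervals. This was proved
by Denjoy~\cite{denjoy} for $C^2$ circle diffeomorphisms, by
Guckenheimer~\cite{guck} for unimodal maps with negative Schwarzian
derivative and a quadratic critical point, and by Yoccoz~\cite{yoccoz} for
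critical circle homeomorphisms. After the work in~\cite{dms,lyub,bl}, the
general theorem for smooth maps with non-flat critical points was obtained by
Martens, de Melo and van Strien~\cite{mms}, see also~\cite{sv}. With flat
critical points there are counterexamples~\cite{hall,demelo}.

Non-flatness in the general theorem includes a symmetry: the map obeys the
same power law on both sides of each critical point. Whether the theorem
survives when the two exponents differ is a basic question about this class,
see the discussion by Kozlovski and van Strien~\cite{ks}, who ruled out
wandering intervals for strongly asymmetric period doubling maps.
Olivares-Vinales and Shen~\cite{os} then proved that asymmetric {\em
unimodal} maps have no wandering intervals. To our knowledge the question has
remained open for multimodal maps and for circle coverings. We show that in
both cases the answer is the opposite of the unimodal one.

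\paragraph{The class of dynamics.}
Our maps are $C^1$, have finitely many critical points and are $C^2$
elsewhere. On each side of a critical point $c$ we require
\[ f(x)=f(c)\pm|\varphi(x)|^{\gamma}\; , \]
where $\gamma>1$ and $\varphi$ is a $C^2$ diffeomorphism defined on a closed
one-sided neighborhood of $c$, with $\varphi(c)=0$. The two exponents, listed
in increasing order, form the {\em type} of $c$. We consider two lists of
types.
\begin{itemize}
\item[(I)] Two critical points, of types $(\alpha_0,\beta_0)$ and
$(\alpha_1,\beta_1)$, where
\[ \frac{1+\alpha_0}{\beta_0}+\frac{1+\alpha_1}{\beta_1}<1\; . \]
\item[(II)] Three critical points, of types $(\alpha_0,\beta_0)$,
$(\alpha_1,\beta_1)$ and $(\ell,\ell)$, where $\ell\geq2$ and
\[ \ell\cdot\min_{i=0,1}(\beta_i-\alpha_i)>\frac{B^2}{B-1}\; ,\qquad
B=\max(\beta_0,\beta_1,2)\; . \]
\end{itemize}
Whenever $\alpha_i<\beta_i$ for $i=0,1$, condition (II) holds for all large
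$\ell$.

\begin{theo}\label{theo:main}
For every list of types which satisfies {\rm (I)} or {\rm (II)} there exist
\begin{enumerate}
\item a map of a compact interval, with negative Schwarzian derivative, all
of whose critical points are turning points,
\item a covering of the circle of any prescribed degree $d\geq2$,
\end{enumerate}
each of which has exactly these critical types and has a wandering interval.
If the orders are integers, then the interval map is a polynomial on each lap
and the covering is piecewise polynomial.
\end{theo}

The choice $\alpha_i=r+1$, $\beta_i=2r+5$ in (I) gives the following.

\begin{coro}
For every integer $r\geq1$ there is a $C^r$ bimodal map with negative
Schwarzian derivative, made of three polynomial branches, which has a
wandering interval.
\end{coro}

By~\cite{os} the number of turning points cannot be lowered. By~\cite{mms}
one cannot take $r=\infty$, since a critical point of finite order of a
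$C^\infty$ map is symmetric. We do not claim that (I) and (II) are sharp. In
particular, we do not decide the case of two weakly asymmetric critical
points without a third one.

\paragraph{The drift.}
Our construction resembles the treatment of wild attractors by Levin and
\'Swi\c{a}tek~\cite{ls}, which develops the approach of~\cite{bkns}. There an
orbit is followed through a self-similar tower and rescaled to a fixed domain
after each step. The loss or gain of scale is read off in the coordinate
$\log|x|$, and the sign of its average, the drift, decides whether the
attractor exists. We borrow the term, and follow an interval instead of a typical
point, in a tower which is self-similar in the logarithmic coordinate
itself. The rescaled induced map is then almost affine, so the invariant
densities and contour integrals of~\cite{ls} are not needed to find the
drift.

Here is an informal outline. Call $\log(1/|x-c|)$ the depth of $x$ at the
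critical point $c$. Floor $k$ of the tower is a range of depths
$[T_k,(1+\delta)T_k]$, and $T_{k+1}=\lambda T_k$. A passage through a side of
order $\beta$ multiplies differences of depths by $\beta$. An interval can
therefore stay in the tower if the drift
\[ \vartheta=\log\lambda-\log\beta \]
is positive. To gain the extra depth we use a second critical passage, which
the interval makes in the company of a point of a critical orbit. The
companion is much closer to the interval than the critical point is, so this
passage contracts strongly but with bounded distortion. Afterwards the
companion has to be removed, or else its own critical point would be trapped
by an attracting cycle. This is where asymmetry enters. The interval lands on
the side of order $\beta$ of the next critical point, while the companion
lands on the side of order $\alpha<\beta$ and is expelled.

Steering critical orbits by long stays near a repelling fixed point is a
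familiar device, see~\cite{hk}. Colli and Vargas~\cite{cv} used a related
construction to get wandering domains for surface diffeomorphisms. Our
selection of parameters is a version of Thurston's pull-back argument.

\section{Induced Dynamics and Itineraries}
The critical points are indexed by $\cI=\{0,1\}$ in case (I) and by
$\cI=\{0,1,*\}$ in case (II). One more index $h$ stands for a homoclinic
orbit. We first isolate the properties of a family of maps which will be
used. Examples are given in Section~\ref{sec:ex}.

\begin{defi}\label{defi:unf}
An {\em unfolding} is a family of continuous maps $f_a$ of an interval or the
circle, where $a=(a_i)_{i\in\cI}$ ranges over a cube centered at $0$, with
the following properties. The constants $\mu$, $\rho>0$ and $K$ do not depend
on $a$.
\begin{enumerate}
\item Some arc carries a coordinate $x\in[-1,1]$ in which $f_a(x)=\mu x$ for
$|x|\leq1/\tau$, where $\tau:=|\mu|>1$.
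\item For each $i\in\cI\cup\{h\}$ there is a point $\xi_i$ with
$2\rho\leq|\xi_i|\leq1-\rho$, near which a fixed iterate of $f_a$ has the
form
\[ \xi_i+y\longmapsto a_i+g_i(y)\; ,\qquad |y|\leq\rho\; . \]
Here $a_h:=0$, $g_i(0)=0$, and $\xi_i$, $g_i(y)$ are continuous in $(a,y)$.
\item The map $g_h$ is $C^2$, with $K^{-1}\leq|g_h'|\leq K$ and
$|g_h''|\leq K$.
\item For $i\in\cI$ the two sides of $0$ are labeled $i^-$ and $i^+$. On each
of them $g_i$ is $C^2$ and
\begin{equation}\label{equ:order}
K^{-1}|y|^{\gamma-1}\leq|g_i'(y)|\leq K|y|^{\gamma-1}\; ,\qquad
\left|\frac{g_i''(y)}{g_i'(y)}\right|\leq\frac{K}{|y|}\; .
\end{equation}
For $i=0,1$ the order $\gamma$ is $\alpha_i$ on $i^-$ and $\beta_i$ on $i^+$.
For $i=*$ it is $\ell$.
\item Either $\mu<-1$, or else $\mu>1$, all $g_i$ are increasing, every $i^+$
is the right side of $0$, and $\xi_h<0$.
\end{enumerate}
\end{defi}

Fix an unfolding. The {\em depth} of a number $y\neq0$ is
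$\dep y=-\log_\tau|y|$. The constants implied by $O(\cdot)$ and $\asymp$ will
depend only on the unfolding.

\paragraph{Words.}
A {\em gate} is one of the symbols $h$, $i^-$, $i^+$. For $e=i^\pm$ let
$\sigma(e)$ be the sign of $y$ on the side $e$, let $\kappa(e)$ be the sign
of $g_i(y)$ there, and let $g_e$ be the restriction of $g_i$ to that side.
These signs do not depend on $a$.

Let $M$ be a large integer and put
\[ \eta=\tau^{-M}\; ,\qquad\Delta=[-\eta,\eta]\; . \]
A {\em letter} is a pair $(n,e)$, where $e$ is a gate and $n\geq M$ is an
integer called the {\em wait}. It describes $n$ iterates near the fixed point
followed by a passage through $e$. With $\epsilon=\sgn\mu$, the orientation
of this letter is $\epsilon^n\sgn g_e'$. The orientation $\ori(W)$ of a
finite word $W$ is the product of the orientations of its letters.

\paragraph{Backward maps.}
For $a\in\Delta^{\cI}$ and a letter $(n,e)$ whose gate belongs to the index
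$i$, define $\psi_{(n,e)}:\Delta\to\Delta$ by
\[ \psi_{(n,e)}(x)=\mu^{-n}(\xi_i+y)\; . \]
If $e=h$, then $y=g_h^{-1}(x)$. Otherwise $y$ is the point in the closure of
the side $e$ for which $|g_i(y)|=|x-a_i|$. When $M$ is large, $y$ exists and
is unique in $[-\rho,\rho]$, and it depends continuously on $(a,x)$. Observe
that
\begin{equation}\label{equ:small}
\rho\,\tau^{-n}\leq|\psi_{(n,e)}(x)|\leq\tau^{-n}\; .
\end{equation}

We call this backward step {\em true} at $x$ if $e=h$ or if $x-a_i$ is
non-zero and has the sign $\kappa(e)$. In that case an iterate of $f_a$,
which depends only on the letter, maps $\psi_{(n,e)}(x)$ to $x$. For a word
$W=w_1\cdots w_j$ put $\psi_W=\psi_{w_1}\circ\cdots\circ\psi_{w_j}$. The
empty word gives the identity.

\begin{lem}\label{lem:real}
Let $\omega_i$, $i\in\cI$, be infinite words. There is $a\in\Delta^{\cI}$
with the following property. Whenever $\omega_i$ begins with a word $W$
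followed by a letter with wait $n$,
\[ a_i=\psi_W(x)\quad\mbox{for some $x$ with}\quad 0<|x|\leq\tau^{-n}\; . \]
\end{lem}
\begin{proof}
Write $\omega_i=w_{i,0}w_{i,1}\cdots$. Consider all arrays $(x_{i,j})$,
$i\in\cI$, $j\geq0$, with entries in $\Delta$. They form a convex set which
is compact in the product topology. Send such an array to
$(\psi_{w_{i,j}}(x_{i,j+1}))$, where the backward maps are computed for the
parameter $a_i=x_{i,0}$. This map is continuous, so it has a fixed point by
the Schauder--Tychonoff theorem. The claim now follows
from~(\ref{equ:small}).
\end{proof}

We say that such a parameter {\em realizes} the words $\omega_i$. The Lemma
does not assert that the backward steps are true. For our words that will be
proved by induction, together with a bound on distortion. The constant $D$ in
the next definition will be provided by Proposition~\ref{prop:floor}.

\begin{defi}
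A word $W$ is {\em good} for $a$ if for every $x\in\Delta$ all steps in the
computation of $\psi_W(x)$ are true, and $|\psi_W''/\psi_W'|\leq D$ on
$\Delta$. Its {\em height} is $\hgt W=\dep\psi_W'(0)$.
\end{defi}

The empty word is good and has height $0$.

\section{The Drift}
Theorem~\ref{theo:main} will be derived from the following statement.

\begin{theo}\label{theo:unf}
In every unfolding whose orders satisfy {\rm (I)} or {\rm (II)} there are
parameters $a$, arbitrarily close to $0$, for which $f_a$ has a wandering
interval.
\end{theo}

\subsection{One floor of the tower.}
Each floor leads from a critical point $c\in\{0,1\}$ to the other one,
$b=1-c$, by way of an auxiliary critical point $s\in\cI$. We allow $s=b$.
Denote the orders of the gates $c^+$, $b^-$, $s^+$ by $\beta$, $\alpha$,
$\gamma$, respectively. Given words $X,Y,Z$ and waits $N,n,m,m'$, put
\begin{equation}\label{equ:words}
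\begin{array}{rcl}
Y^+&=&Y\,(n,b^-)\,Z\,(m',h)\; ,\\[2pt]
X^+&=&X\,(N,s^+)\,Y\,(n,b^-)\,Z\,(m,h)\; .
\end{array}
\end{equation}
We will impose the sign conditions
\begin{equation}\label{equ:signs}
\begin{array}{c}
\ori(X)\,\epsilon^{N}=\kappa(c^+)\sigma(s^+)\; ,\qquad
\ori(Y)\,\epsilon^{n}=\kappa(s^+)\sigma(b^+)\; ,\\[2pt]
\ori(Z)\,\epsilon^{m}=\ori(Z)\,\epsilon^{m'}=\kappa(b^-)\sgn\xi_h\; .
\end{array}
\end{equation}
If $\mu<0$, they just prescribe the parities of the four waits. If $\mu>0$,
they hold automatically by the last item of Definition~\ref{defi:unf}.

The proof of the next Proposition is postponed until Section~\ref{sec:est}.

\begin{prop}\label{prop:floor}
There is a constant $D$, depending only on the unfolding, such that the
following holds for all sufficiently large $M$. Suppose that $a$ realizes
$(\omega_i)$, that $X,Y,Z$ are good for $a$, and that
\begin{itemize}
\item $\omega_c$ begins with $X^+$ and $\omega_s$ begins with $Y^+$,
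\item $\omega_b$ begins with $Z$ followed by a letter with wait $q\geq m+M$,
\item $m-m'\geq2\alpha M$ and conditions~(\ref{equ:signs}) hold.
\end{itemize}
Define
\[ t'=\frac{\hgt Z+m'}{\alpha}\; ,\qquad t=\frac{\hgt Z+m}{\alpha}\; ,\qquad
L=\hgt X+N+\frac{\hgt Y+n+t'}{\gamma}\; . \]
Then:
\begin{enumerate}
\item The words $Y^+$ and $X^+$ are good, and
\[ \hgt Y^+=\hgt Y+n+t'+O(1)\; ,\qquad\hgt X^+=L+t-t'+O(1)\; . \]
\item Let $I$ be the interval of all $v$ on the side $b^+$ with
$t'+M\leq\dep v\leq t$. There is a continuous map $H$ from $I$ into the side
$c^+$ such that a fixed positive iterate of $f_a$ sends $\xi_c+H(v)$ to
$\xi_b+v$ for all $v\in I$, and
\begin{equation}\label{equ:H}
\beta\dep H(v)=L+\dep v-t'+O(1)\; .
\end{equation}
\end{enumerate}
\end{prop}

The order $\gamma$ affects the constant term in~(\ref{equ:H}), but not the
slope. This is what makes a positive drift possible.

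\subsection{Construction of the tower.}
Subscripts of $\alpha,\beta$ and of the constants $\lambda,\nu,\Lambda$
introduced below are read modulo $2$. On floor $k\geq0$ we take
$c\equiv k$ and $b\equiv k+1$ modulo $2$. We take $s=b$ in case (I) and $s=*$
in case (II). The order of $s^+$ is thus $\gamma_k=\beta_{k+1}$ in case (I)
and $\gamma_k=\ell$ in case (II).

\paragraph{Choice of the constants.}
We choose $\lambda_k\geq2$ and $\nu_k>0$ so that the {\em drift}
\[ \vartheta_k:=\log\lambda_k-\log\beta_k \]
is positive for both parities of $k$, and so that the following inequalities
hold. In case (I) we require
\begin{equation}\label{equ:I}
\nu_k>\alpha_k\; ,\qquad
\beta_k>\frac{(1+\nu_{k+1})\lambda_k}{\beta_{k+1}}+1+\nu_k\; .
\end{equation}
For $\nu_k=\alpha_k$ and $\lambda_k=\beta_k$ the second inequality is exactly
(I), which also implies $\beta_k>2$. It is therefore enough to increase these
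values slightly. In case (II) we take $\lambda_k=\lambda$ and $\nu_k=\nu$
independent of $k$ and require
\begin{equation}\label{equ:II}
\nu\lambda>1+\nu\; ,\qquad
\beta_k>\frac{(1+\nu)\lambda}{\ell}+\alpha_k\; .
\end{equation}
By (II), this holds when $\lambda$ is slightly larger than $B$ and $\nu$ is
slightly larger than $1/(\lambda-1)$.

For a small $\delta>0$ put
\[ \Lambda_k=\beta_k-\frac{\delta}{2}(\lambda_k-\beta_k)\; . \]
We assume that $0<\Lambda_k+\delta\lambda_k\leq\lambda_k$, and will decrease
$\delta$ once more in Lemma~\ref{lem:waits}. Finally, for a large number $T$
define
\[ T_0=T\; ,\qquad T_{k+1}=\lambda_kT_k\; . \]

\paragraph{Choice of the words.}
Let $X_0,Y_0,Z_0$ be empty. Given $X_k,Y_k,Z_k$ and the waits
$N_k,n_k,m_k,m_k'$ specified below, form $X_k^+$ and $Y_k^+$
by~(\ref{equ:words}) and set
\[ (X_{k+1},Y_{k+1},Z_{k+1})=
\begin{cases}
(Y_k^+,\,X_k^+,\,X_k^+)&\mbox{in case (I),}\\
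(Z_k,\,Y_k^+,\,X_k^+)&\mbox{in case (II).}
\end{cases} \]
In this way each critical point keeps its current word, which is extended
whenever that point plays the role of $c$ or $s$. The words of the point $i$
increase to an infinite word $\omega_i$. On floor $k$ the words $X_k^+$,
$Y_k^+$, $Z_k$ are prefixes of $\omega_c$, $\omega_s$, $\omega_b$. The wait
which follows $Z_k$ in $\omega_b$ is
\[ q_k=n_k\quad\mbox{in case (I),}\qquad\quad
q_k=N_{k+1}\quad\mbox{in case (II).} \]

The true heights depend on the parameter, which has not been chosen yet. We
use instead {\em nominal heights}, equal to $0$ for the empty word and
otherwise given by
\[ \nom Y_k^+=(1+\nu_{k+1})T_{k+1}\; ,\qquad
\nom X_k^+=(\Lambda_k+\delta\lambda_k)T_k\; . \]
The waits are chosen as integers which satisfy~(\ref{equ:signs}) and
\begin{equation}\label{equ:waits}
\begin{array}{rcl}
m_k'&\doteq&\alpha_{k+1}T_{k+1}-\nom Z_k\; ,\\[2pt]
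m_k&\doteq&(1+\delta)\alpha_{k+1}T_{k+1}-\nom Z_k\; ,\\[2pt]
n_k&\doteq&\nu_{k+1}T_{k+1}-\nom Y_k\; ,\\[2pt]
N_k&\doteq&\Lambda_kT_k-(1+\nu_{k+1})T_{k+1}/\gamma_k-\nom X_k\; ,
\end{array}
\end{equation}
where $\doteq$ means that the two sides differ by at most $1$.

\begin{lem}\label{lem:waits}
If $\delta$ is small enough, there is $\zeta>0$, independent of $T$ and $k$,
such that each of the numbers
\[ m_k'\; ,\quad m_k-m_k'\; ,\quad q_k-m_k\; ,\quad n_k\; ,\quad N_k \]
is at least $\zeta T_k-2$.
\end{lem}
\begin{proof}
We have $\nom X_k^+\leq T_{k+1}$. Hence in both cases
$\nom Z_k\leq T_k\leq T_{k+1}/2$, which gives $m_k'\geq T_{k+1}/2-1$. Also,
$m_k-m_k'\geq\delta T_{k+1}-2$.

In case (I) we have $Y_k=Z_k$ and $\nom X_k\leq(1+\nu_k)T_k$. Thus
$n_k\geq T_{k+1}/2-1$ and
\begin{align*}
q_k-m_k&\geq\left[\nu_{k+1}-(1+\delta)\alpha_{k+1}\right]T_{k+1}-2\; ,\\
N_k&\geq\left[\Lambda_k-(1+\nu_{k+1})\lambda_k/\beta_{k+1}-1-\nu_k\right]T_k-1\; .
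\end{align*}
Both brackets are positive for small $\delta$ by~(\ref{equ:I}).

In case (II) we have $X_{k+1}=Z_k$, $\nom X_k\leq T_k$ and
$\nom Y_k\leq(1+\nu)T_k$. Thus
\begin{align*}
n_k&\geq\left[\nu\lambda-1-\nu\right]T_k-1\; ,\\
N_k&\geq\left[\Lambda_k-(1+\nu)\lambda/\ell-1\right]T_k-1\; ,\\
q_k-m_k&\geq\left[\Lambda_{k+1}-(1+\nu)\lambda/\ell
-(1+\delta)\alpha_{k+1}\right]T_{k+1}-2\; .
\end{align*}
These brackets are positive for small $\delta$ by~(\ref{equ:II}).
\end{proof}

\subsection{A conditional proof of Theorem~\ref{theo:unf}.}
Assume Proposition~\ref{prop:floor}. Fix $\delta$ as above and an arbitrarily
large $M$. For large $T$, Lemma~\ref{lem:waits} shows that all waits are at
least $M$, that $q_k\geq m_k+M$ and that $m_k-m_k'\geq2\alpha_{k+1}M$. By
Lemma~\ref{lem:real} some $a\in\Delta^{\cI}$ realizes $(\omega_i)$. Since
$|a_i|\leq\tau^{-M}$, it is enough to find a wandering interval for $f_a$.

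By induction on $k$, the words $X_k,Y_k,Z_k$ are good and
Proposition~\ref{prop:floor} applies on floor $k$. Denote the objects which
it provides by $t_k'$, $t_k$, $L_k$, $H_k$ and $I_{k+1}$.

\paragraph{Accumulation of errors.}
Let $E_k$ be the largest value of $|\hgt W-\nom W|$ for $W=X_k,Y_k,Z_k$. Then
$E_0=0$. From~(\ref{equ:waits}), using $\alpha_{k+1}>1$ and $\gamma_k\geq2$,
we get in turn
\begin{equation}\label{equ:err}
\begin{array}{rcl}
|t_k'-T_{k+1}|&\leq&E_k+1\; ,\\[2pt]
|t_k-t_k'-\delta T_{k+1}|&\leq&2\; ,\\[2pt]
|\hgt Y_k+n_k+t_k'-(1+\nu_{k+1})T_{k+1}|&\leq&2E_k+2\; ,\\[2pt]
|L_k-\Lambda_kT_k|&\leq&2E_k+2\; .
\end{array}
\end{equation}
The first claim of the Proposition now gives $E_{k+1}\leq2E_k+O(1)$. Hence
\[ E_k=O(2^k)=O(T_k/T)\; . \]

\paragraph{The effect of the drift.}
Let $o(1)$ denote quantities which tend to $0$ as $T\to\infty$, uniformly in
$k$. Take $k\geq1$. The intervals $I_k$ and $H_k(I_{k+1})$ lie on the same
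side $c^+$, where $c\equiv k$. By~(\ref{equ:err}), the depths of the
endpoints of $I_k$, divided by $T_k$, are
\[ 1+o(1)\qquad\mbox{and}\qquad1+\delta+o(1)\; . \]
By~(\ref{equ:H}) and~(\ref{equ:err}), the same rescaled depths for the images
under $H_k$ of the endpoints of $I_{k+1}$ are
\begin{align*}
\frac{\Lambda_k}{\beta_k}+o(1)
&=1-\frac{\delta}{2}\left(e^{\vartheta_k}-1\right)+o(1)\; ,\\
\frac{\Lambda_k+\delta\lambda_k}{\beta_k}+o(1)
&=1+\delta+\frac{\delta}{2}\left(e^{\vartheta_k}-1\right)+o(1)\; .
\end{align*}
Since the drift is positive, for large $T$ the intermediate value theorem
yields
\[ H_k(I_{k+1})\supset I_k\qquad\mbox{for all }k\geq1\; . \]
Put $J_k=\xi_{k\bmod2}+I_k$. By the second claim of the Proposition, a
positive iterate of $f_a$ maps $J_k$ injectively into $J_{k+1}$. So, for the
non-degenerate interval $J=J_1$ there are times $S_k\to\infty$ with
$f_a^{S_k}(J)\subset J_{2k}$. The intervals $J_{2k}$ converge to the point
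$\xi_0$.

\paragraph{The interval $J$ is wandering.}
For even $k$ the good word $X_k$ is a prefix of $\omega_0$ and is followed by
the wait $N_k$. By Lemma~\ref{lem:real}, the forward orbit of $a_0$ contains
a point $x$ with $0<|x|\leq\tau^{-N_k}$. Since $N_k\to\infty$ and $a_0$ is an
iterate of $\xi_0$, the point $\xi_0$ is not periodic.

The $\omega$-limit set of every point of $J$ contains $\xi_0$, and so it is
not a periodic orbit. Suppose that $f_a^i(J)$ meets $f_a^{i+j}(J)$ for some
$i\geq0$ and $j\geq1$. Then $f_a^{S_k}(J)$ meets $f_a^{S_k+j}(J)$ for all
large $k$. In the limit we obtain $f_a^j(\xi_0)=\xi_0$, a contradiction. This
proves Theorem~\ref{theo:unf}, subject to Proposition~\ref{prop:floor}.

\section{Uniform Estimates}\label{sec:est}
In this section we prove Proposition~\ref{prop:floor}. For the moment let $D$
be arbitrary and let $M$ be so large that $\eta D\leq1$. Several times we
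will also require $\eta$ to be smaller than a constant which depends only on
the unfolding. None of the implied constants will depend on $D$ or $M$, which
will allow us to choose $D$ at the end.

\subsection{Two rules of computation.}
If $W$ is good, then $|\psi_W'|$ differs from $\tau^{-\hgt W}$ on $\Delta$ by
a factor of at most $\exp(\eta D)\leq\exp(1)$. So for distinct
$x,x'\in\Delta$,
\begin{equation}\label{equ:mean}
\ori(W)\,\frac{\psi_W(x)-\psi_W(x')}{x-x'}\asymp\tau^{-\hgt W}\; ,
\end{equation}
and in particular the left-hand side is positive.

We say that a $C^2$ function $u$ on $\Delta$ has {\em rate} $w$ if
\[ |u'|\asymp\tau^{-w}\qquad\mbox{and}\qquad u''/u'=O(1)\; . \]
If in addition $|u|\asymp\tau^{-w}$, we say that $u$ has {\em size} $w$. The
following rules will be applied a bounded number of times, so the constants
in these definitions remain uniform.

\begin{lem}\label{lem:rules}
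\begin{enumerate}
\item Let $W$ be good, $n\geq M$ and $i\in\cI\cup\{h\}$. If
$v:\Delta\to[-\rho,\rho]$ has rate $w$ and $v'=O(1)$, then
$\psi_W(\mu^{-n}(\xi_i+v))$ has rate $\hgt W+n+w$.
\item Let $e\neq h$ be a gate of order $\gamma$. If $u$ has size $w$, has the
sign $\kappa(e)$ and satisfies $|u|\leq2\eta$, then $v=g_e^{-1}\circ u$ has
size $w/\gamma$ and the sign $\sigma(e)$. Also, $|v|\leq\rho$ and $v'=O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
In the first claim the estimate of the derivative is immediate. The ratio of
the second derivative to the first is at most
$D\tau^{-n}|v'|+|v''/v'|$, and $D\tau^{-n}\leq1$.

In the second claim,~(\ref{equ:order}) gives $|g_e(y)|\asymp|y|^\gamma$.
Hence $|v|\asymp\tau^{-w/\gamma}$ and
$|v'|=|u'|/|g_e'(v)|\asymp|v|\leq\rho$. Finally,
\[ \frac{v''}{v'}=\frac{u''}{u'}-\frac{g_e''(v)}{g_e'(v)}\,v'=O(1) \]
by the second estimate in~(\ref{equ:order}).
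\end{proof}

Each function $u$ below is a difference of two points of $\Delta$, so the
condition $|u|\leq2\eta$ will be automatic.

\subsection{Proof of Proposition~\ref{prop:floor}.}
\paragraph{Passage through $b^-$.}
For $j=m$ and $j=m'$ put $u_j=\psi_{Z(j,h)}-a_b$. By the hypothesis on
$\omega_b$ we have $a_b=\psi_Z(x_1)$, where
$|x_1|\leq\tau^{-q}\leq\eta\tau^{-j}$. If $\eta\leq\rho/2$, then
by~(\ref{equ:small}) the difference $\psi_{(j,h)}(x)-x_1$ has modulus
$\asymp\tau^{-j}$ and sign $\epsilon^j\sgn\xi_h$ for every $x\in\Delta$.
By~(\ref{equ:mean}) and~(\ref{equ:signs}), $u_j$ has modulus
$\asymp\tau^{-\hgt Z-j}$ and sign $\kappa(b^-)$. Thus the next backward step,
through $b^-$, is true.

The first rule of Lemma~\ref{lem:rules}, applied to $g_h^{-1}$, shows that
$u_j$ has size $\hgt Z+j$. Put $v_j=g_{b^-}^{-1}\circ u_j$. By the second
rule, $v_{m'}$ has size $t'$, $v_m$ has size $t$, and both have the sign
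$\sigma(b^-)=-\sigma(b^+)$. In particular $\tau^{-t'}=O(1)$.

All steps in the computation of
\[ \psi_{Y^+}=\psi_Y\left(\mu^{-n}(\xi_b+v_{m'})\right) \]
are therefore true, and by the first rule $\psi_{Y^+}$ has rate
$\hgt Y+n+t'$.

\paragraph{Passage through $s^+$.}
Since $Y^+$ is a prefix of $\omega_s$, there is $x_2\in\Delta$ with
\[ a_s=\psi_Y\left(\mu^{-n}(\xi_b+v_{m'}(x_2))\right)\; . \]
For $x\in\Delta$ define
\[ u(x)=\psi_Y\left(\mu^{-n}(\xi_b+\tau^{-t'}x)\right)-a_s\; . \]
If $\eta$ is small, then $|\tau^{-t'}x|\leq\frac12|v_{m'}(x_2)|\leq\rho$. So
$u$ is well defined, and $\tau^{-t'}x-v_{m'}(x_2)$ has modulus
$\asymp\tau^{-t'}$ and sign $\sigma(b^+)$. By~(\ref{equ:mean}),
(\ref{equ:signs}) and the first rule, $u$ has size $\hgt Y+n+t'$ and sign
$\kappa(s^+)$. Hence the backward step through $s^+$ is true at
$a_s+u(x)$. Applying the second rule and then the first one, we see that
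\[ \Psi:=\psi_X\left(\mu^{-N}(\xi_s+g_{s^+}^{-1}\circ u)\right) \]
has rate $L$. A fixed iterate of $f_a$ maps $\Psi(x)$ to
$\xi_b+\tau^{-t'}x$. By~(\ref{equ:signs}),
\begin{equation}\label{equ:orient}
\sgn\Psi'=\ori(X)\epsilon^N\cdot\sigma(s^+)\kappa(s^+)\cdot\ori(Y)\epsilon^n
=\kappa(c^+)\sigma(b^+)\; .
\end{equation}

\paragraph{Proof of the first claim.}
The function $\tau^{t'}v_m$ has size $t-t'\geq2M$. Its values are
$O(\eta^2)$, so they lie in $\Delta$ when $\eta$ is small.
From~(\ref{equ:words}),
\[ \psi_{X^+}=\Psi\circ(\tau^{t'}v_m)\; . \]
It follows that all steps in the computation of $\psi_{X^+}$ are true and, by
the chain rule, that $\psi_{X^+}$ has rate $L+t-t'$.

We have bounded $|\psi_W''/\psi_W'|$ for $W=Y^+$ and $W=X^+$ by a constant
which depends only on the unfolding. Take this constant as $D$. Then both
words are good, and their heights differ from their rates by $O(1)$.

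\paragraph{Proof of the second claim.}
Since $X^+$ is a prefix of $\omega_c$, we have $a_c=\Psi(x_3)$, where $x_3$
is a value of $\tau^{t'}v_m$. Thus $x_3$ has sign $-\sigma(b^+)$ and modulus
$\asymp\tau^{t'-t}$.

Let $v\in I$. Then $\tau^{t'}v$ belongs to $\Delta$, has sign $\sigma(b^+)$
and has modulus at least $\tau^{t'-t}$. Consequently $\tau^{t'}v-x_3$ has
sign $\sigma(b^+)$ and modulus $\asymp\tau^{t'}|v|$. By the mean value
theorem and~(\ref{equ:orient}), the number $\Psi(\tau^{t'}v)-a_c$ has sign
$\kappa(c^+)$ and depth $L+\dep v-t'+O(1)$. We can therefore define
\[ H(v)=g_{c^+}^{-1}\left(\Psi(\tau^{t'}v)-a_c\right)\; . \]
Estimate~(\ref{equ:H}) follows from $|g_{c^+}(y)|\asymp|y|^\beta$. Under
fixed iterates of $f_a$ the point $\xi_c+H(v)$ goes first to
$\Psi(\tau^{t'}v)$ and then to $\xi_b+v$. The proofs of
Proposition~\ref{prop:floor} and Theorem~\ref{theo:unf} are complete.

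\section{Interval Maps and Circle Coverings}\label{sec:ex}
To obtain Theorem~\ref{theo:main} it remains to exhibit unfoldings. The
coordinate in Definition~\ref{defi:unf} comes from Sternberg's
theorem~\cite{stern}.

\begin{fact}\label{fact:stern}
A $C^2$ local diffeomorphism of the line with a fixed point of multiplier
$\mu$, $|\mu|>1$, is conjugate near that point to $x\mapsto\mu x$ by an
increasing $C^2$ diffeomorphism.
\end{fact}

\subsection{Interval maps.}
Place the critical points at $0,1$ in case (I) and at $-1,0,1$ in case (II).
Distribute the given types among them in any way. For a large $R$ set
$f(0)=R$, $f(1)=-R$ and, in case (II), $f(-1)=V$, where initially $V=-R$.
Between consecutive critical points $c<c'$ define $f$ by these values and by
\[ f'(z)=\mbox{const}\cdot(z-c)^{\gamma-1}(c'-z)^{\gamma'-1}\; , \]
where $\gamma,\gamma'$ are the prescribed one-sided orders. On the two outer
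laps let
\[ f(z)=f(c)\pm A\,|z-c|^{\gamma}\; , \]
where $c$ is the adjacent critical point, $\gamma$ is the prescribed order,
and the sign makes $c$ a turning point. The positive coefficient $A$ is
denoted by $A_-$ on the left and by $A_+$ on the right.

On each lap $\log|f'|$ has a negative second derivative, so
\[ Sf=(\log|f'|)''-\tfrac12\left((\log|f'|)'\right)^2<0\; . \]
If the orders are integers, then each branch is a polynomial.

\paragraph{The fixed point.}
On $[0,1]$ the map $f$ equals $R$ times a fixed decreasing function, whose
only zero is simple and lies in $(0,1)$. Hence for large $R$ the inverse of
this branch is a contraction of $[-2,2]$ into $(0,1)$. Fix such an $R$. The
fixed point $p$ of this contraction has multiplier $\mu<-1$ under $f$. Each
point of $[-2,2]$ has a backward orbit in $(0,1)$ which converges to $p$.

\paragraph{The critical orbits.}
Choose $A_-$ so that $f(-R)=p$. Let $p'>1$ be the preimage of $p$ on the
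right lap. For the value of $A_+$ at which $f(R)=p$ we have $f(R)<R=p'$. For
the larger value at which $f(R)=R$ we have $f(R)>p'$. At some intermediate
value, $f(R)=p'\in(1,R)$. With this choice the critical orbits are
\[ 0\mapsto R\mapsto p'\mapsto p\; ,\qquad 1\mapsto-R\mapsto p\; , \]
and also $-1\mapsto-R\mapsto p$ in case (II). The point $p'$ has a preimage
in $(0,1)$, so it lies on a homoclinic orbit of $p$ which contains no
critical points. A compact interval slightly larger than $[-R,R]$ on both
sides is mapped into its own interior, and this persists under small changes
of the parameters.

\paragraph{The parameters.}
Now vary $A_-$, $A_+$ and, in case (II), also $V$. The branch on $[0,1]$ does
not change, so neither does the linearizing coordinate at $p$. Let the
numbers $a_i$ be the coordinates of the points $f^2(R)$, $f(-R)$ and, in case
(II), $f(V)$.

The point $f^2(R)$ depends only on $A_+$ and is strictly increasing in it.
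The remaining points do not depend on $A_+$. In case (I), $f(-R)$ is strictly
monotone in $A_-$. In case (II),
\[ (f(-R),f(V))=\left(V+A_-(R-1)^\gamma,\;V+A_-|V+1|^\gamma\right)\; , \]
and the Jacobian with respect to $(A_-,V)$ at $V=-R$ is
$-\gamma A_-(R-1)^{2\gamma-1}\neq0$. In both cases $a$ can be used as the
parameter of the family near $a=0$.

Take $\xi_i$ and $\xi_h$ close to $p$ on the backward orbits of the critical
points and of $p'$. The iterate which leads from $\xi_h$ back to $p$ is a
local diffeomorphism. The one which starts at $\xi_i$ consists of a single
critical passage, preceded and followed by local diffeomorphisms. All these
diffeomorphisms depend continuously on $a$ in the $C^2$ topology. On each
side of a critical point $c$ the function $f-f(c)$ changes only by a factor
close to $1$. This gives the estimates of Definition~\ref{defi:unf} with
uniform constants. The first part of Theorem~\ref{theo:main} follows from
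Theorem~\ref{theo:unf}.

\subsection{Perturbations and circle coverings.}
The explicit formulas above are not essential.

\begin{prop}\label{prop:pert}
Let $f$ be a map of our class which sends the circle to itself or a compact
interval into its interior. Suppose that some of its critical points $c_i$,
$i\in\cI$, have types as in {\rm (I)} or {\rm (II)}, and that $p$ is a
repelling fixed point. Assume that each $c_i$ lies on a homoclinic orbit of
$p$ which contains no other critical point, and that $p$ has a homoclinic
orbit without critical points. Assume also one of the following:
\begin{itemize}
\item $f'(p)<-1$;
\item $f$ is locally increasing, the orders $\beta_i$ occur on the right of
$c_i$, and the homoclinic orbit without critical points leaves $p$ to the
left.
\end{itemize}
Let $\chi_i$ be $C^2$ functions, equal to $1$ near $c_i$ and supported in
sufficiently small neighborhoods of $c_i$. Then $f+\sum_i\theta_i\chi_i$ has
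a wandering interval for some arbitrarily small $\theta\in\RR^{\cI}$.
\end{prop}
\begin{proof}
The chosen homoclinic orbits accumulate only at $p$. We may thus assume that
the supports of the $\chi_i$ are disjoint, that they avoid a neighborhood of
$p$, and that they contain no critical point and no point of these orbits
except for the $c_i$. For small $\theta$ the perturbed map has the same
critical points and types as $f$.

Use Fact~\ref{fact:stern} at $p$ and pick $\xi_i,\xi_h$ close to $p$ on the
backward parts of the homoclinic orbits. The map $g_h$ does not depend on
$\theta$. The iterate which starts near $\xi_i$ has the form
\[ \xi_i+y\longmapsto Q_i\left(f(P_i(y))+\theta_i\right)\; , \]
where $P_i$ and $Q_i$ are fixed $C^2$ local diffeomorphisms with $P_i(0)=c_i$
and $Q_i(f(c_i))=0$. In the parameters $a_i=Q_i(f(c_i)+\theta_i)$ the family
is an unfolding, and Theorem~\ref{theo:unf} applies.
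\end{proof}

\paragraph{Proof of the second part of Theorem~\ref{theo:main}.}
Consider $z\mapsto dz$ on $\RR/\ZZ$ with the fixed point $p=0$. Choose the
$c_i$ among the three points $(jd+1)/d^3$, $j=0,1,2$. Their denominators in
lowest terms are exactly $d^3$. So the forward orbit of $c_i$ and its
backward orbit $(c_i/d^n)_{n\geq1}$ form a homoclinic orbit of $0$ which
meets these three points only at $c_i$. The homoclinic orbit
$(-1/d^n)_{n\geq0}$ leaves $0$ to the left. It avoids the three points
because $2d+1<d^3-1$.

Let $\phi$ be an increasing circle homeomorphism of our class which fixes
each $c_i$, is the identity outside small neighborhoods of these points, and
has no other critical points. Give it the prescribed type at each $c_i$, with
the larger order on the right. Then $f(z)=d\,\phi(z)$ satisfies the
hypotheses of Proposition~\ref{prop:pert}, and its perturbations with small
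$\theta$ are coverings of degree $d$ with the same critical types. If the
orders are integers, then $\phi$ and the $\chi_i$ can be taken piecewise
polynomial. This finishes the proof of Theorem~\ref{theo:main}.

\end{document}
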